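\documentclass[11pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\E}{\operatorname{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}

\begin{document}
\title{Multi-Hop Relaying Near Capacity: A Cube-Root Law}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the transmission of one of $M$ messages over a cascade of $k\ge2$
identical discrete memoryless channels within $n$ time steps. The relays may apply
arbitrary causal processing. For every channel with capacity $C$ and positive
dispersion, we show that the smallest backoff $nC-\log M$ at error probability
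$\epsilon\le1/2$ is, up to factors that depend only on the channel,
\[
n^{2/3}\Big(k\log\frac{en}{k}+\log\frac1\epsilon\Big)^{1/3},
\]
whenever this quantity is at most a small multiple of $n$. Hence already with one
relay, i) the second-order term has order $n^{2/3}(\log n)^{1/3}$ instead of
$\sqrt n$, and ii) the reliability function vanishes like $(C-R)^3$ instead of
$(C-R)^2$. The coding scheme runs a streaming code on each link and lets the relays
retract what they have forwarded. The converse shows that a link operated close to
capacity has outages during which no relaying strategy can keep the next link full.

We also treat a source whose bits arrive at a constant rate $R$. The least latency per
hop is shown to have order $(C-R)^{-2}\log\frac1{C-R}$, which determines the order of
the information velocity near capacity.
\end{abstract}

\section{Introduction}
A message often reaches its destination through a chain of relays, each of which
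listens and transmits at the same time. If the links are copies of a discrete
memoryless channel (DMC) and there is no deadline, the relays cost nothing, since
decode-forward achieves the capacity $C$ of one link \cite{CEG}. Their cost under a
deadline is much less understood. For one bit and two binary symmetric channels, the
question was studied in \cite{HPS,JL}, and Ling and Scarlett \cite{LS21} proved that
two hops have the same error exponent as one. They extended this equality to all DMCs
in the limit of zero rate \cite{LS23}. When the number of hops is proportional to the
deadline, the largest feasible ratio is called the information velocity. It is positive
by the work of Rajagopalan and Schulman \cite{RS}; see also \cite{LS22}. For packet
erasure links with acknowledgments it is known exactly \cite{DPK}.

At rates close to capacity, a single link with dispersion $V>0$ obeys a square-root
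law. The backoff from $nC$ at a fixed error probability below $1/2$ has order $\sqrt n$
\cite{Strassen,PPV}, and the error exponent at a rate $R$ near $C$ has order $(C-R)^2$
\cite{Gallager,AW}. For relay channels, error exponents were bounded in
\cite{BL,Tan}, and Fong and Tan \cite{FT} gave bounds of different orders on the
second-order term of the Gaussian degraded relay channel. On a cascade, converses of
the cut-set type return the single-link behavior. Block Markov decode-forward, with the
block length optimized, has a backoff of order $n^{2/3}(k\log(n/\epsilon))^{1/3}$ over
$k$ hops. To our knowledge, it has been open whether this gap is due to the schemes or
to the converses, even for two binary symmetric channels.

In this paper, we close the gap up to constant factors for every DMC with $V>0$. The
difficulty lies in the position of a relay. If it waits until it can decode, the next
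link stands idle. If it does not wait, it spends part of the next link on noise. One
might hope to avoid both losses by a suitable code at the source, or by forwarding lists
or compressed observations. We show that no such method changes the order of the
backoff, which is $n^{2/3}(k\log(en/k)+\log(1/\epsilon))^{1/3}$.

Our coding scheme is built on the streaming code of Lee, Tan and Khisti \cite{LTK}.
There, each block encodes the fresh message jointly with all earlier ones, and the
receiver decodes the whole past again after each block. At a distance $\rho$ from
capacity, the receiver is then wrong only about a recent stretch of the stream, whose
length has an exponential tail on the scale $\rho^{-2}$. We use this code to carry
editing instructions, so that a relay can forward its current estimate at once and
retract it later. Retraction over tree codes, and its analysis by a union bound over
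space-time paths, go back to \cite{Schulman,RS}, where a constant factor in rate is given
up. The combination replaces the product $k\log(n/\epsilon)$ of block Markov coding by
the sum $k\log(en/k)+\log(1/\epsilon)$.

The converse shows that these stretches of wrong decisions cannot be designed away. We
prove that, in any window of time, a link either wastes capacity or is exposed to an
outage. An outage is caused by a slight excess of noise, and while it lasts the next
link loses a constant fraction of its capacity, whatever the relay does. The losses are
then added up along a cut that moves downstream as time advances. Several ingredients
have precedents. That good codes become uninformative just beyond their threshold is
known from area theorems \cite{AKtB,PSS}. The tension between the signal and the noise
in a relay's output underlies the capacity bounds of \cite{Zhang,WOX}. Perturbing the
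channel in a single window is the method of \cite{Pinsker,Sahai} for fixed-delay codes,
and the comparison with an auxiliary law follows the meta-converse of \cite{PPV}.

Two extensions are also given. For a source whose bits arrive at a constant rate, we
find the order of the least end-to-end latency. For channels with $V=0$, we show that
the backoff has a smaller order, so the hypothesis $V>0$ is exactly what the law
requires.

Section~\ref{sec:model} defines the model. The main theorems are stated in
Section~\ref{sec:main} and proved in Section~\ref{sec:proof}.
Section~\ref{sec:ext} contains the extensions, and Section~\ref{sec:concl} concludes.

\subsection{Notation}
Logarithms are natural, $[i:j]=\{i,\dots,j\}$, $x^+=\max\{x,0\}$ and $x^-=(-x)^+$.
Boldface denotes vectors of length $\ell$. We write $D(\cdot\|\cdot)$ for relative
entropy and $\|\cdot\|$ for total variation distance.

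Let $W$ be a DMC with finite alphabets $\cX$ and $\cY$, and let $W_x=W(\cdot|x)$. Without
loss of generality, the rows $W_x$ are distinct and every output is reachable. We use
the following quantities.
\begin{itemize}
\item $C$ is the capacity and $Q$ is the unique capacity-achieving output distribution.
It is positive, and $D(W_x\|Q)\le C$ for all $x$, with equality on the support of every
capacity-achieving input distribution \cite[Sec.~4.5]{Gallager}.
\item The information density is $i(x;y)=\log\frac{W(y|x)}{Q(y)}$, extended additively to
sequences.
\item The dispersion $V$ is the minimum of $\E[\operatorname{Var}(i(X;Y)|X)]$ over
capacity-achieving input distributions.
\item $\omega$ is the smallest positive entry of $W$, and
$b=\log\frac1{\omega\min_yQ(y)}$. On pairs with $W(y|x)>0$, the values of $i(x;y)$ lie in
an interval of length $b$.
\end{itemize}
We use Hoeffding's inequality \cite{Hoeffding} in two forms. A centered random variable
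$\xi$ with range of length $b$ satisfies $\E e^{\lambda\xi}\le e^{\lambda^2b^2/8}$. A sum
of at most $n$ martingale differences, each with conditional range of length $b$, exceeds
$u>0$ with probability at most $e^{-2u^2/(nb^2)}$.

\section{Model}\label{sec:model}
The network has nodes $0,\dots,k$. Link $j\in[1:k]$ leads from node $j-1$ to node $j$.
At time $t$ it has input $X_{j,t}$ and output $Y_{j,t}$. The links are independent
copies of $W$, and there is no feedback. We write $Y_j^t=(Y_{j,1},\dots,Y_{j,t})$.

\begin{definition}[Relay code]\label{def:code}
An $(n,k,M,\epsilon)$-relay code consists of
\begin{itemize}
\item a source encoder, which maps a message $G$, uniform on $[1:M]$, to
$(X_{1,1},\dots,X_{1,n})$,
\item for each $j\in[1:k-1]$ and $t\in[1:n]$, a relay function, which maps $Y_j^{t-1}$ to
$X_{j+1,t}$, and
\item a decoder, which maps $Y_k^n$ to an estimate $\hat G$,
\end{itemize}
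such that $\Pr(\hat G\ne G)\le\epsilon$.
\end{definition}

Let $M^*(n,k,\epsilon)$ be the largest feasible $M$, and let $\epsilon^*(n,k,M)$ be the
smallest feasible $\epsilon$. Private or shared randomness does not change these
quantities, because its best realization can be fixed. For $k=2$ the network is a
special case of the degraded relay channel of \cite{CEG}.

\section{Main Results}\label{sec:main}
For $2\le k\le n$ and $0<\epsilon<1$, define
\begin{equation}\label{eq:Lambda}
\Lambda:=k\log\frac{en}{k}+\log\frac1\epsilon,\qquad
\delta:=\Big(\frac\Lambda n\Big)^{1/3}.
\end{equation}
Thus $n\delta=n^{2/3}\Lambda^{1/3}$. The next two theorems identify this as the order of
the backoff, uniformly in $n$, $k$ and $\epsilon$.

\begin{theorem}[Achievability]\label{thm:ach}
Let $W$ be a DMC with $V>0$. There is $\delta_0>0$, depending only on $W$, such that
$\delta\le\delta_0$ implies
\begin{equation}
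\log M^*(n,k,\epsilon)\ge nC-c_2\,n^{2/3}\Lambda^{1/3},\qquad c_2:=2+16Cb^2 .
\end{equation}
\end{theorem}

\begin{theorem}[Converse]\label{thm:conv}
Let $W$ be a DMC with $V>0$, and let $\epsilon_0\in(0,1)$. There are $c_1,\delta_0>0$,
depending only on $W$ and $\epsilon_0$, such that $\epsilon\le\epsilon_0$ and
$\delta\le\delta_0$ imply
\begin{equation}
\log M^*(n,k,\epsilon)\le nC-c_1\,n^{2/3}\Lambda^{1/3}.
\end{equation}
\end{theorem}

The following corollary, proved in Appendix~\ref{app:cor}, specializes the theorems to
the usual asymptotic regimes. In part 2), $c_1$ is the constant for $\epsilon_0=1/2$.

\begin{corollary}\label{cor}
Let $V>0$ and fix $k\ge2$.
\begin{enumerate}
\item (Fixed error probability.) For every $\epsilon\in(0,1)$,
\[
\log M^*(n,k,\epsilon)=nC-\Theta\big(n^{2/3}(\log n)^{1/3}\big).
\]
\item (Moderate and large deviations.) Let $M_n=\lceil e^{n(C-\rho_n)}\rceil$. Suppose
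that $\rho_n\to0$ and $n\rho_n^3/\log n\to\infty$, or that $\rho_n$ equals a sufficiently
small positive constant. Then
\[
c_2^{-3}\le\liminf_{n\to\infty}\frac{-\log\epsilon^*(n,k,M_n)}{n\rho_n^3}
\le\limsup_{n\to\infty}\frac{-\log\epsilon^*(n,k,M_n)}{n\rho_n^3}\le c_1^{-3}.
\]
\end{enumerate}
\end{corollary}

By part 1), the two-hop channel has no normal approximation. At any rate
$C-O(1/\sqrt n)$ its error probability tends to one. By part 2), its reliability
function has order $(C-R)^3$ near capacity. The equality of the one-hop and two-hop
exponents, which holds in the zero-rate limit \cite{LS23}, therefore fails at high rates
for every DMC with $V>0$.

For fixed $k$, block Markov coding already attains these orders, and the new content is
the converse. The streaming scheme is what gives the correct joint dependence on $k$ and
$\epsilon$. For example, the constants in part 2) do not depend on $k$.

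\section{Proofs of the Main Theorems}\label{sec:proof}

\subsection{Proof of Theorem \ref{thm:ach}}\label{sec:ach}
We describe the scheme for a general backoff $\rho>0$ and block length $\ell$ with
\begin{equation}\label{eq:rhoell}
\rho\le b^2/4,\qquad \ell\ge b^2/\rho^2,\qquad e^{\ell(C-\rho)}\ge6 .
\end{equation}
Let $M_0=\lfloor e^{\ell(C-\rho)}\rfloor-2$, so that $\log M_0\ge\ell(C-\rho)-1$. The
data form a sequence $m=(m_1,m_2,\dots)$ over $[1:M_0]$. The message is
$(m_1,\dots,m_N)$ for an $N$ chosen below, and the later entries equal $1$. In this
subsection, $t$ counts blocks of $\ell$ channel uses.

An \emph{instruction} acts on a finite string over $[1:M_0]$. It either appends a given
symbol, deletes the last symbol (if there is one), or holds the string unchanged. The set
$\mathcal A$ of instructions has $M_0+2\le e^{\ell(C-\rho)}$ elements.

\subsubsection{Encoding}
Fix a capacity-achieving input distribution $P_X$. For each link $j$, each $t\ge1$ and
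each $a^t\in\mathcal A^t$, draw a codeword $\mathbf x_{j,t}(a^t)$ from $P_X^\ell$,
independently of all others. In block $t$, node $j-1$ chooses an instruction $A_{j,t}$
and sends $\mathbf x_{j,t}(A_{j,1},\dots,A_{j,t})$. Let $S_{j-1}(t)$ be the result of
applying these $t$ instructions to the empty string.

The source appends $m_t$ in block $t$. At the end of block $t$, node $j\ge1$ forms an
estimate $\hat S_j(t)$ of $S_{j-1}(t)$ as described below, with $\hat S_j(0)$ empty. In
block $t+1$, relay $j$ moves its own string one step toward this estimate:
\begin{itemize}
\item if $S_j(t)=\hat S_j(t)$, it holds;
\item if $S_j(t)$ is a proper prefix of $\hat S_j(t)$, it appends the next symbol of
$\hat S_j(t)$;
\item otherwise, it deletes.
\end{itemize}

\subsubsection{Decoding}
At the end of block $t$, node $j$ discards its earlier decisions and decodes all $t$
instructions with the sequential threshold rule of \cite{LTK}. Having chosen
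$\hat a^{u-1}$, it looks for an instruction $a_u$ such that, for some
$a_{u+1},\dots,a_t$,
\begin{equation}\label{eq:test}
\sum_{v=u}^t i\big(\mathbf x_{j,v}(\hat a^{u-1},a_u,\dots,a_v);\bY_{j,v}\big)
>(t-u+1)\ell(C-\rho).
\end{equation}
Here $\bY_{j,v}$ is the output of link $j$ in block $v$. If exactly one $a_u$ qualifies,
it becomes $\hat a_u$. Otherwise $\hat a_u$ is ``hold.'' The string $\hat S_j(t)$ is the
result of applying $\hat a^t$ to the empty string. After $T=\lfloor n/\ell\rfloor$
blocks, the destination outputs the first $N$ symbols of $\hat S_k(T)$.

\subsubsection{Error analysis}
Let $\Delta_{j,t}$ be $t$ minus the length of the longest common prefix of $\hat a^t$ and
$(A_{j,1},\dots,A_{j,t})$, and let $\Delta_{j,0}=0$. For a string $S$, let $\lambda(S)$ be
the length of its longest common prefix with $m$, and define its \emph{progress} by
\[
\varphi(S):=2\lambda(S)-|S|\le\lambda(S).
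\]
An instruction changes the progress by at most one. Hence
\begin{equation}\label{eq:p1}
\varphi(\hat S_j(t))\ge\varphi(S_{j-1}(t))-2\Delta_{j,t}.
\end{equation}
We claim that every relay satisfies
\begin{equation}\label{eq:p2}
\varphi(S_j(t+1))\ge\min\{\varphi(S_j(t))+1,\ \varphi(\hat S_j(t))\}.
\end{equation}
Write $S$, $S'$ and $\hat S$ for $S_j(t)$, $S_j(t+1)$ and $\hat S_j(t)$.
\begin{itemize}
\item If the relay holds, then $S'=\hat S$.
\item Suppose that it appends. If $S'$ is a prefix of $m$, the progress rises by one.
If not, then $\varphi(\hat S)\le\varphi(S')$, because $\hat S$ extends $S'$.
\item Suppose that it deletes. If $S$ is not a prefix of $m$, the progress rises by one.
If it is, then $\varphi(\hat S)\le\lambda(\hat S)\le|S|-1=\varphi(S')$, because $S$ is not
a prefix of $\hat S$.
\end{itemize}
This proves \eqref{eq:p2}. Iterating it from
$\varphi(S_j(0))=\varphi(\hat S_j(0))=0$ gives
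$\varphi(S_j(t))\ge\min_{0\le u\le t}[\varphi(\hat S_j(u))+t-u-1]$. Together with
\eqref{eq:p1}, induction on the node index yields
\begin{equation}\label{eq:path}
\varphi(\hat S_k(T))\ge\min_{0\le t_1\le\dots\le t_k=T}
\Big[\varphi(S_0(t_1))+T-t_1-k-2\sum_{j=1}^k\Delta_{j,t_j}\Big].
\end{equation}

Let $\mathcal F_{j-1}$ be generated by $m$ and by the codebooks and outputs of links
$1,\dots,j-1$ at all times. It determines all instructions on link $j$ and all
$\Delta_{j',t}$ with $j'<j$. By Lemma~\ref{lem:tail}, stated at the end of this
subsection, $\E[e^{\Delta_{j,t}}|\mathcal F_{j-1}]\le1+\sum_{d\ge1}e^{-d}\le2$. So for
every fixed $t_1,\dots,t_k$,
\begin{equation}\label{eq:mgf}
\E\exp\Big\{\sum_{j=1}^k\Delta_{j,t_j}\Big\}\le2^k .
\end{equation}
The minimum in \eqref{eq:path} is over at most $\binom{T+k}{k}\le(2en/k)^k$ sequences.
By the union bound and Markov's inequality, the probability that some sequence has
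$\sum_j\Delta_{j,t_j}\ge3\Lambda$ is at most
\[
(4en/k)^ke^{-3\Lambda}\le(en/k)^{3k}e^{-3\Lambda}=\epsilon^3\le\epsilon .
\]
Outside this event, $\varphi(S_0(t))=t$ and $k\le\Lambda$ give
$\lambda(\hat S_k(T))\ge T-7\Lambda$. We therefore take $N=\lfloor T-7\Lambda\rfloor$,
which is at least $n/\ell-8\Lambda$. Some realization of the codebooks then has error
probability at most $\epsilon$, and if $n/\ell>8\Lambda$,
\begin{equation}\label{eq:count}
\log M=N\log M_0\ge nC-n\rho-\frac n\ell-8C\ell\Lambda .
\end{equation}
Finally, let $\rho=\delta$ and $\ell=\lceil b^2/\delta^2\rceil$. For small $\delta$,
condition \eqref{eq:rhoell} holds, $\ell\le2b^2/\delta^2$, and
$n/\ell\ge\Lambda/(2b^2\delta)>8\Lambda$. Since $\Lambda=n\delta^3$, the right side of
\eqref{eq:count} is at least $nC-(2+16Cb^2)n\delta$. \hfill$\blacksquare$

The lemma used above is a non-asymptotic form of the error estimate in \cite{LTK}. Its
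proof is in Appendix~\ref{app:tail}.

\begin{lemma}\label{lem:tail}
Under \eqref{eq:rhoell}, $\Pr(\Delta_{j,t}=d\,|\,\mathcal F_{j-1})\le e^{-2d}$ for all
$j$, $t$ and $d\ge1$.
\end{lemma}

\subsection{Proof of Theorem \ref{thm:conv}}
Fix an $(n,k,M,\epsilon)$-relay code. Let $\theta$, $c$ and $a$ be the constants of
Lemma~\ref{lem:outage}, stated at the end of this subsection. Put $\beta=C+b+1$ and
$\eta=(1-\epsilon_0)/8$, and fix a constant $K\ge64a$ with
\begin{equation}\label{eq:K}
\exp\{(c-\theta K/8)/\beta\}\le\eta .
\end{equation}
The phrase ``for small $\delta$'' means for $\delta$ below a threshold that depends only
on $W$ and $\epsilon_0$. In this subsection, $t$ counts channel uses.

\subsubsection{Stages and windows}
We distinguish two cases, according to the larger term of $\Lambda$.
\begin{itemize}
\item Case A: $k\log(en/k)\ge\Lambda/2$. Let $r=k-1$.
\item Case B: $\log(1/\epsilon)>\Lambda/2$. Let $r=1$.
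\end{itemize}
Set $J=\lceil K/\delta\rceil$ and $\ell=\lfloor n/(rJ)\rfloor$. Divide the first $rJ\ell$
time steps into $r$ consecutive \emph{stages}, each made of $J$ \emph{windows} of length
$\ell$. In stage $j$ we examine links $j$ and $j+1$.

Since $\Lambda\ge k$, we have $n/k\ge\delta^{-3}$. For small $\delta$ it follows that
\begin{equation}\label{eq:sizes}
\Lambda\ge3k\log\frac1\delta,\qquad r\ell\ge\frac{n\delta}{4K},\qquad
\frac1{4K}\le\ell\delta^2\le\frac{\Lambda}{Kr}.
\end{equation}
In particular, $\ell$ is large enough for Lemma~\ref{lem:outage}, and
$\theta\delta\ell\ge2$. Let
\[
p:=\exp\{-a(1+\ell\delta^2)\}.
\]

\subsubsection{Waste and outage}
Fix a stage $j$. We define labels $(U_w,O_w)$ for its windows $w=1,\dots,J$ in order.
Let $\bX$ and $\bY$ be the input and output of link $j$ in window $w$, and let $\bZ$ be
the output of link $j+1$ in that window. Let $Y^-$ consist of all outputs of link $j$
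before the window. The input of link $j+1$ in the window is a function $f(Y^-,\bY)$. Put
\[
\Psi(\mathbf z|\mathbf x,y^-):=\sum_{\mathbf y}W^\ell(\mathbf y|\mathbf x)\,
W^\ell(\mathbf z|f(y^-,\mathbf y)).
\]
The \emph{history} of the window is
$\Xi_w:=(Y^-,U_1,O_1,\dots,U_{w-1},O_{w-1})$. The earlier labels will be functions of
variables from earlier times. As there is no feedback, the law of $(\bY,\bZ)$ given
$(\Xi_w,\bX)$ is therefore
$W^\ell(\mathbf y|\bX)W^\ell(\mathbf z|f(Y^-,\mathbf y))$.

A history $\xi$ of positive probability is called \emph{slack} if
$I(\bX;\bY|\Xi_w=\xi)\le\ell(C-\theta\delta)$, and \emph{tight} otherwise. Define two
distributions on $\cY^\ell$ as follows. The first is
$q_\xi:=\frac12(P_{\bY|\Xi_w=\xi}+Q^\ell)$. The second, $q'_\xi$, is the distribution
supplied by Lemma~\ref{lem:outage} for the conditional law given $\xi$ if $\xi$ is tight,
and is $Q^\ell$ if $\xi$ is slack. For histories of probability zero, both are $Q^\ell$.
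The \emph{waste} and the \emph{outage indicator} of the window are
\begin{align}
U_w&:=\Big\lfloor\sum_{x\in\bX}\big(C-D(W_x\|Q)\big)
+\log\frac{2q_{\Xi_w}(\bY)}{Q^\ell(\bY)}\Big\rfloor,\label{eq:U}\\
O_w&:=\mathbf 1\big\{\Psi(\bZ|\bX,Y^-)\le e^{\ell(C-c)}q'_{\Xi_w}(\bZ)\big\},\label{eq:O}
\end{align}
where the sum runs over the $\ell$ entries of $\bX$.

We have $0\le U_w\le\beta\ell$. Moreover $2q_\xi\ge P_{\bY|\Xi_w=\xi}$, and
$I(\bX;\bY)=\E\sum_{x\in\bX}D(W_x\|Q)-D(P_{\bY}\|Q^\ell)$ for any input law. These facts
and Lemma~\ref{lem:outage} give
\begin{align}
\E[U_w|\Xi_w=\xi]&\ge\theta\delta\ell-1\ge\theta\delta\ell/2
&&\text{if $\xi$ is slack},\label{eq:slack}\\
\Pr(O_w=1|\Xi_w=\xi)&\ge p&&\text{if $\xi$ is tight}.\label{eq:tight}
\end{align}

\subsubsection{Lossy stages}
Call a stage \emph{lossy} if some $O_w$ equals $1$ or if $\sum_wU_w\ge c\ell$. Let $J_s$
and $J_t=J-J_s$ be the numbers of its windows with slack and tight histories. Each history
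determines the earlier histories and labels of its stage. We condition successively on
$\Xi_J,\dots,\Xi_1$ and use \eqref{eq:slack}, \eqref{eq:tight} and $e^{-x}\le1-x/2$ on
$[0,1]$. This gives
\[
\E\Big[(1-p)^{-J_t}\prod_w(1-O_w)\Big]\le1,\qquad
\E\exp\Big\{\frac{\theta\delta}{4\beta}J_s-\frac1{\beta\ell}\sum_wU_w\Big\}\le1 .
\]
By Markov's inequality, $\delta J\ge K$ and \eqref{eq:K},
\begin{equation}\label{eq:two}
\Pr(\text{not lossy},\,J_t\ge J/2)\le e^{-pJ/2},\qquad
\Pr(\text{not lossy},\,J_s\ge J/2)\le\eta .
\end{equation}
Let $\mathcal L$ be the event that at least $r/2$ stages are lossy.

In Case A, let $x=en/k$. Then $\delta^3\le2e(\log x)/x\le4/\sqrt x$, so
$\log x\le8\log(1/\delta)$ for $\delta\le1/4$. By \eqref{eq:sizes} and $k\le2r$,
\[
a\ell\delta^2\le\frac{4a\log x}{K}\le\frac12\log\frac1\delta .
\]
Hence $pJ\ge Ke^{-a}\delta^{-1/2}$. For small $\delta$, \eqref{eq:two} shows that each
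stage fails to be lossy with probability at most $2\eta$. Markov's inequality, applied to
the number of such stages, gives
\begin{equation}\label{eq:LA}
\Pr(\mathcal L)\ge1-4\eta=\epsilon_0+4\eta\qquad\text{(Case A)}.
\end{equation}

In Case B there is one stage. If $\Pr(J_t\ge1)\ge1/2$, then \eqref{eq:tight} at the first
tight window gives $\Pr(\mathcal L)\ge p/2$. Otherwise $\Pr(J_s=J)\ge1/2$, and
\eqref{eq:two} gives $\Pr(\mathcal L)\ge1/2-\eta\ge p/2$, since $p\le1/e$. By
\eqref{eq:sizes}, $a\ell\delta^2\le\frac12\log(1/\epsilon)$ and $\epsilon\le\delta^3$. So for
small $\delta$,
\begin{equation}\label{eq:LB}
\Pr(\mathcal L)\ge\tfrac12e^{-a}\sqrt\epsilon\ge2\epsilon\qquad\text{(Case B)}.
\end{equation}

\subsubsection{A moving cut}
We now show that correct decoding is unlikely on $\mathcal L$. Fix an array $\sigma$ of
possible values for all $rJ$ labels. Let $w_j$ be the first window of stage $j$ in which
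$\sigma$ records an outage, with $w_j=\infty$ if there is none. Assign a link $j(t)$ to each
time $t$ as follows. In stage $j$, let $j(t)=j$ in the windows $w<w_j$ and $j(t)=j+1$ in
the windows $w\ge w_j$. After stage $r$, let $j(t)=k$. The function $j(t)$ is
nondecreasing.

The true law $P$ of the message and all outputs can be sampled window by window, and link
by link within each window. The times after stage $r$ count as one more window. In window
$w_j$ of stage $j$, we may equally draw $\bZ$ first, from $\Psi(\cdot|\bX,Y^-)$, and then
draw $\bY$ from its conditional law given $(\bX,Y^-,\bZ)$.

Define an auxiliary law $P_\sigma$ by the same procedure, with one change in each window.
The outputs of link $j(t)$ are drawn
\begin{itemize}
\item from $q_\xi$ in a window $w<w_j$ of stage $j$,
\item from $q'_\xi$ in window $w_j$ of stage $j$, and
\item i.i.d.\ from $Q$ at all other times.
\end{itemize}
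Here $\xi$ is formed from the earlier outputs of link $j$ and the entries of $\sigma$ for
the earlier windows of stage $j$. If $\Psi(\bZ|\bX,Y^-)=0$, then $\bY$ is given a fixed
value.

Call $Y_{h,t}$ \emph{downstream} if $h\ge j(t)$. Under $P_\sigma$, each block of downstream
outputs is drawn from a law that depends only on downstream outputs drawn before it. For
$h>j(t)$, this holds because $X_{h,t}$ is a function of $Y_{h-1}^t$ and $j(\cdot)$ is
nondecreasing. For $h=j(t)$, it holds because $\xi$ involves only outputs of link $j$ at
times $t'$ with $j(t')\le j$. The downstream outputs are thus independent of $G$. They
include $Y_k^n$, so
\begin{equation}\label{eq:guess}
P_\sigma(\hat G=G)=1/M .
\end{equation}

Next, let
\[
N_\sigma:=\sum_t\Big[i(X_{j(t),t};Y_{j(t),t})-D(W_{X_{j(t),t}}\|Q)\Big],
\]
where the sum is over all $t\in[1:n]$ outside the windows $w_j$. Consider an outcome of
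positive $P$-probability whose labels equal $\sigma$. At this outcome, the histories used
by $P_\sigma$ are the true ones, and $\log(P/P_\sigma)$ is a sum of one term per window.
\begin{itemize}
\item A window $w<w_j$ contributes $\log\frac{W^\ell(\bY|\bX)}{q_\xi(\bY)}$. By
\eqref{eq:U}, this is at most its part of $N_\sigma$ plus $\ell C-U_w+\log2$.
\item The window $w_j$ contributes $\log\frac{\Psi(\bZ|\bX,Y^-)}{q'_\xi(\bZ)}$. By
\eqref{eq:O}, this is at most $\ell(C-c)$.
\item Every other time contributes at most its part of $N_\sigma$ plus $C$.
\end{itemize}
As $U_w\ge0$, each lossy stage saves at least $c\ell$. If $\sigma$ has at least $r/2$ lossy
stages, then at every such outcome
\begin{equation}\label{eq:ratio}
\log\frac{P}{P_\sigma}\le nC+N_\sigma-\frac{cr\ell}{2}+rJ\log2 .
\end{equation}

\subsubsection{Error analysis}
Let $u=cr\ell/8$, and suppose that $\log M\ge nC-u$. Under $P$, each $N_\sigma$ is a sum of
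martingale differences with conditional ranges of length at most $b$. It depends on
$\sigma$ only through $(w_1,\dots,w_r)$, which takes at most $(J+1)^r$ values. The number
of arrays $\sigma$ is at most $(2\beta\ell+2)^{rJ}$. By Hoeffding's inequality,
\eqref{eq:guess} and \eqref{eq:ratio},
\begin{equation}\label{eq:final}
P(\hat G=G,\ \mathcal L)\le(J+1)^re^{-2u^2/(nb^2)}+(4\beta\ell+4)^{rJ}e^{-2u}.
\end{equation}

We bound the two terms using \eqref{eq:sizes}, which gives $u\ge cn\delta/(32K)$. In the
first term, $r\log(J+1)\le\Lambda$ for small $\delta$, while $u^2/n$ is at least a constant
times $n\delta^2=\Lambda/\delta$. In the second term, $J\le2K/\delta\le2K\sqrt{4K\ell}$ and
$\ell$ is large, so $rJ\log(4\beta\ell+4)\le u$. Also $u$ is at least a constant times
$\Lambda/\delta^2$. Hence, for small $\delta$, both terms are at most $e^{-2\Lambda}$, and
\[
\Pr(\hat G\ne G)\ge\Pr(\mathcal L)-2e^{-2\Lambda}\ge\Pr(\mathcal L)-2\epsilon\delta^6 .
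\]
By \eqref{eq:LA} or \eqref{eq:LB}, the right side exceeds $\epsilon$ for small $\delta$.
This is a contradiction. Therefore $\log M<nC-u$, and the theorem holds with
$c_1=c/(32K)$. \hfill$\blacksquare$

The following lemma, proved in Appendix~\ref{app:outage}, is the only step of the converse
that uses $V>0$.

\begin{lemma}\label{lem:outage}
Let $V>0$. There are constants $\theta,c,\delta_1,\ell_1>0$ and $a\ge1$, depending only on
$W$, such that the following holds for $0<\delta\le\delta_1$ and $\ell\ge\ell_1$. Let $\bX$
have any law on $\cX^\ell$, and let $f:\cY^\ell\to\cX^\ell$ be any function. Let $\bY$ be
the output of $W^\ell$ with input $\bX$, let $\bZ$ be the output of an independent copy of
$W^\ell$ with input $f(\bY)$, and let $\Psi$ be the resulting channel from $\bX$ to $\bZ$.
If $I(\bX;\bY)>\ell(C-\theta\delta)$, then some distribution $q'$ on $\cY^\ell$ satisfies
\[
\Pr\big(\Psi(\bZ|\bX)\le e^{\ell(C-c)}q'(\bZ)\big)\ge\exp\{-a(1+\ell\delta^2)\}.
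\]
\end{lemma}

\begin{remark}
It is essential that $c$ does not shrink with $\delta$. An excess of noise of size $\delta$
removes only $O(\delta\ell)$ nats from the relay's observation, but it removes $c\ell$ nats
from what the relay can pass on in the same window.
\end{remark}

\begin{remark}
The proof uses only that $X_{j+1,t}$ is a function of $Y_j^t$. Theorem~\ref{thm:conv}
therefore also holds for relays without unit delay.
\end{remark}

\section{Extensions}\label{sec:ext}

\subsection{Streaming sources and information velocity}
Suppose that independent uniform bits arrive at $R$ nats per channel use, so that the
source knows $\lfloor\tau R/\log2\rfloor$ of them at the end of time $\tau$.

\begin{definition}[Streaming relay code]
An $(R,k,\epsilon,d)$-streaming relay code consists of
\begin{itemize}
\item source functions, which map the bits known before time $t$ to $X_{1,t}$,
\item relay functions as in Definition~\ref{def:code}, for all $t\ge1$, and
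\item for each $\tau\ge1$, a decoder, which maps $Y_k^{\tau+d}$ to an estimate of all bits
known at time $\tau$,
\end{itemize}
such that each of these estimates is wrong with probability at most $\epsilon$. The nodes
may share randomness that is independent of the bits and the noise.
\end{definition}

Let $d^*(R,k,\epsilon)$ be the least feasible latency $d$. The next theorem is proved in
Appendix~\ref{app:stream}.

\begin{theorem}\label{thm:stream}
Let $V>0$. There are $c_3,c_4,\kappa_0>0$, depending only on $W$, such that for
$0<C-R\le\kappa_0$, $k\ge2$ and $0<\epsilon\le1/2$,
\[
c_3\le\frac{(C-R)^2\,d^*(R,k,\epsilon)}{k\log\frac1{C-R}+\log\frac1\epsilon}\le c_4 .
\]
\end{theorem}

Letting $k\to\infty$, we see that the information velocity $k/d^*$ has order
$(C-R)^2/\log\frac1{C-R}$. For packet erasure links with acknowledgments, the velocity
vanishes only linearly in $C-R$ \cite{DPK}.

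\subsection{Channels with zero dispersion}
\begin{theorem}
Let $C>0$ and $V=0$. Then $\log M^*(n,k,\epsilon)\ge nC-O(\sqrt{n\Lambda})$ whenever
$\Lambda/n$ is sufficiently small. The constants depend only on $W$.
\end{theorem}
\begin{proof}
Use the scheme of Section~\ref{sec:ach} with an input distribution for which $i(X;Y)=C$
almost surely. Take $\rho=\sqrt{\Lambda/n}$ and $\ell=\lceil2/\rho\rceil$. The bound
\eqref{eq:DT} in Appendix~\ref{app:tail} now equals $e^{-d\ell\rho}\le e^{-2d}$. This
replaces Lemma~\ref{lem:tail}, which is the only place where the first two conditions in
\eqref{eq:rhoell} are used. The claim follows from \eqref{eq:count}.
\end{proof}
Since $\sqrt{n\Lambda}=n\delta^{3/2}$, Theorem~\ref{thm:conv} fails for every such channel.

\section{Conclusion}\label{sec:concl}
We determined the order of the backoff from capacity in a cascade of identical DMCs,
jointly in the deadline, the number of hops and the error probability. A single relay
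changes the square-root law of one link into a cube-root law. Streaming codes with
retraction attain the optimal order, and the converse applies to every causal relaying
strategy.

The constants $c_1$ and $c_2$ do not match, and we do not know whether the normalized
backoff has a limit. Finding it would presumably require a rate that varies over time and
some form of compress-forward during outages. We have not treated Gaussian links or links
with feedback. Our codebooks are random and our decoders are exhaustive. Explicit
asymptotically good tree codes have recently been constructed \cite{DO,Wang}, but we have
not examined whether they can be used at the gaps to capacity needed here.

\appendices

\section{Proof of Corollary \ref{cor}}\label{app:cor}
For fixed $k$ and $\epsilon$, we have $\Lambda=(k+o(1))\log n$. Part 1) follows from the two
theorems with $\epsilon_0=\epsilon$.

For part 2), fix $\gamma>0$ and let $\epsilon=\exp\{-\gamma^3n\rho_n^3\}$. Then
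$\delta=(\gamma+o(1))\rho_n$. For the values of $\gamma$ used below, this is less than
$\delta_0$ when $\rho_n$ is small enough. If $\gamma<1/c_2$, Theorem~\ref{thm:ach} gives
$M^*(n,k,\epsilon)\ge M_n$ for large $n$. If $1/c_1<\gamma<2/c_1$, Theorem~\ref{thm:conv}
gives $M^*(n,k,\epsilon)<M_n$ for large $n$. Discarding the worst messages of a code does
not increase its error probability, so these statements imply
$\epsilon^*(n,k,M_n)\le\epsilon$ and $\epsilon^*(n,k,M_n)>\epsilon$, respectively. Let
$\gamma$ tend to $1/c_2$ and to $1/c_1$. \hfill$\blacksquare$

\section{Proof of Lemma \ref{lem:tail}}\label{app:tail}
Given $\mathcal F_{j-1}$, the instructions on link $j$ are fixed, and the codebook and
noise of that link keep their original law. Let $u=t-d+1$ and $\Gamma=d\ell(C-\rho)$. If
$\Delta_{j,t}=d$, then $\hat a^{u-1}$ is correct and $\hat a_u$ is not. So either the true
continuation fails the test \eqref{eq:test}, or a continuation with $a_u\ne A_{j,u}$ passes
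it.

There are at most $e^\Gamma$ continuations of the second kind. The codewords of each, in
blocks $u,\dots,t$, are independent of the channel outputs. Let $\Sigma$ be a sum of
$d\ell$ independent copies of $i(X;Y)$, where $(X,Y)$ has law $P_X\times W$. By a change of
measure, each wrong continuation passes with probability
$\E[e^{-\Sigma}\mathbf 1\{\Sigma>\Gamma\}]$. Hence, as in the dependence-testing bound of
\cite{PPV},
\begin{equation}\label{eq:DT}
\Pr(\Delta_{j,t}=d\,|\,\mathcal F_{j-1})
\le\Pr(\Sigma\le\Gamma)+\E\big[e^{\Gamma-\Sigma}\mathbf 1\{\Sigma>\Gamma\}\big]
=\E e^{-(\Sigma-\Gamma)^+}.
\end{equation}
Let $s=4\rho/b^2\le1$. Since $x^+\ge sx$, Hoeffding's inequality bounds the right side by
\[
\E e^{-s(\Sigma-\Gamma)}\le\exp\{d\ell(-s\rho+s^2b^2/8)\}
=\exp\{-2d\ell\rho^2/b^2\}\le e^{-2d}. \eqno\blacksquare
\]

\section{Proof of Lemma \ref{lem:outage}}\label{app:outage}

\subsection{A worse channel with no new transitions}
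Let $\mathcal W$ be the set of channels $\tilde W$ with $\tilde W(y|x)=0$ whenever
$W(y|x)=0$. We first show that some $\bar W\in\mathcal W$ has capacity $\bar C<C$. This is
the classical fact that the sphere-packing exponent is finite just below capacity, and we
include the argument.

The mutual information $I(P,\tilde W)$ is continuous, concave in $P$ and convex in
$\tilde W$, and both domains are compact and convex. By the minimax theorem, there are
$\bar P$ and $\bar W\in\mathcal W$ such that the capacity of $\bar W$ is
$\bar C=\min_{\tilde W\in\mathcal W}I(\bar P,\tilde W)$. If $\bar P$ does not achieve the
capacity of $W$, then $\bar C\le I(\bar P,W)<C$. If it does, define
\[
W^{(s)}(y|x)=W(y|x)\big[1-s\big(i(x;y)-D(W_x\|Q)\big)\big]
\]
on the support of $W$. This channel lies in $\mathcal W$ for small $s$. We have
$I(\bar P,W^{(s)})\le\sum_x\bar P(x)D(W^{(s)}_x\|Q)$. At $s=0$, the right side equals $C$
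and has derivative $-\E[\operatorname{Var}(i(X;Y)|X)]\le-V<0$. So again $\bar C<C$.

Put $\theta=(C-\bar C)/2$ and $W'=(1-\delta)W+\delta\bar W$. By convexity, the capacity of
$W'$ is at most $C$. For $\delta\in(0,1)$ and all $x$, $y$,
\begin{equation}\label{eq:Wprime}
W'(y|x)\ge\omega\bar W(y|x),\qquad
D(W'_x\|W_x)\le\sum_{y:W(y|x)>0}\frac{(W'(y|x)-W(y|x))^2}{W(y|x)}\le\frac{\delta^2}{\omega}.
\end{equation}
Let $d_0>0$ be the least total variation distance between two rows of $W$. Choose
$c\in(0,C/3)$ and $\delta_1\in(0,1)$ so small that
\begin{equation}\label{eq:cchoice}
(2+\log|\cX|)\sqrt{\frac{2(\sqrt{6c}+\delta_1)}{\omega d_0}}\le\theta,\qquad
\frac{\delta_1^2}{\omega}\le\frac c2 .
\end{equation}
Let $\ell_1=2/c$ and $a=C/(c\omega)$.

\subsection{The relay cannot fill the next link under $W'$}
Let $\bY'$ be the output of $(W')^\ell$ with input $\bX$, and let $\bZ'$ be the output of
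$W^\ell$ with input $f(\bY')$. We claim that
\begin{equation}\label{eq:claim}
I(\bX;\bZ')\le\ell(C-3c).
\end{equation}
Suppose not. We will show that most entries of $\bX$ can then be recovered from
$(\bY',\bZ')$, and that this forces $I(\bX;\bY)\le\ell(C-\theta\delta)$, contrary to the
hypothesis.

Both $I(\bX;\bY')$ and $I(\bY';\bZ')$ are at most $\ell C$, and $\bX-\bY'-\bZ'$ is a Markov
chain. Hence
\begin{align}
I(\bX;\bY'|\bZ')&=I(\bX;\bY')-I(\bX;\bZ')\le3c\ell,\label{eq:I1}\\
I(\bY';\bZ'|\bX)&=I(\bY';\bZ')-I(\bX;\bZ')\le3c\ell.\label{eq:I2}
\end{align}
For $h\in[1:\ell]$, let $\mu_h$ be the conditional law of $Y'_h$ given
$(\bZ',Y'_1,\dots,Y'_{h-1})$. Let $\nu_h$ be its conditional law given these variables and
$\bX$. By the chain rule, the left sides of \eqref{eq:I1} and \eqref{eq:I2} equal
$\sum_h\E D(\nu_h\|\mu_h)$ and $\sum_h\E D(\nu_h\|W'_{X_h})$, respectively. Pinsker's
inequality, Jensen's inequality and $\|W'_x-W_x\|\le\delta$ give
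\[
\frac1\ell\sum_h\E\|\mu_h-W_{X_h}\|\le\sqrt{6c}+\delta .
\]
Let $\hat X_h$ be an input whose row of $W$ is nearest to $\mu_h$. It is a function of
$(\bY',\bZ')$. If $\hat X_h\ne X_h$, then $\|\mu_h-W_{X_h}\|\ge d_0/2$. So
\begin{equation}\label{eq:bits}
\frac1\ell\sum_h\Pr(\hat X_h\ne X_h)\le\frac{2(\sqrt{6c}+\delta)}{d_0}.
\end{equation}

Now couple $\bY$ and $\bY'$. Let $\mathbf B$ have i.i.d.\ Bernoulli$(\delta)$ entries,
independent of $(\bX,\bY)$. If $B_h=0$, let $Y'_h=Y_h$. If $B_h=1$, draw $Y'_h$ afresh from
$\bar W_{X_h}$. Then draw $\bZ'$ from $W^\ell(\cdot|f(\bY'))$. By \eqref{eq:Wprime},
\[
\Pr(B_h=1|\bX,\bY',\bZ')=\frac{\delta\bar W(Y'_h|X_h)}{W'(Y'_h|X_h)}\le\frac\delta\omega .
\]
It follows that
\begin{equation}\label{eq:eh}
e_h:=\Pr(\hat X_h\ne X_h|B_h=1)\le\Pr(\hat X_h\ne X_h)/\omega .
\end{equation}
Let $\mathcal T=\{h:B_h=1\}$. Then
\begin{align*}
I(\bX;\bY)&=I(\bX;\bY|\mathbf B)\\
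&\overset{(a)}{\le}I(\bX;\bY'|\mathbf B)+I(\bX;Y_{\mathcal T}|\bY',\bZ',\mathbf B)\\
&\overset{(b)}{\le}\ell(C-2\theta\delta)+H(X_{\mathcal T}|\bY',\bZ',\mathbf B)\\
&\le\ell(C-2\theta\delta)+\delta\sum_hH(X_h|\hat X_h,B_h=1)\\
&\overset{(c)}{\le}\ell(C-2\theta\delta)+\delta(2+\log|\cX|)\sum_h\sqrt{e_h}\\
&\overset{(d)}{\le}\ell(C-\theta\delta).
\end{align*}
The steps are justified as follows.
\begin{itemize}
\item In $(a)$, we add $(\bY',\bZ')$ to the observation and use the chain rule. Given
$(\bY',\mathbf B)$, the vector $\bZ'$ is independent of $\bX$, and the entries of $\bY$
outside $\mathcal T$ are known.
\item In $(b)$, the channel from $\bX$ to $\bY'$ given $\mathbf B$ is a product channel
whose average capacity is $\ell((1-\delta)C+\delta\bar C)$. Also, given
$(\bX,\bY',\bZ',\mathbf B)$, the law of $Y_{\mathcal T}$ depends only on $\mathcal T$ and
$X_{\mathcal T}$.
\item Step $(c)$ is Fano's inequality, with the binary entropy of $e_h$ bounded by
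$2\sqrt{e_h}$.
\item Step $(d)$ follows from Jensen's inequality, \eqref{eq:bits}, \eqref{eq:eh} and
\eqref{eq:cchoice}.
\end{itemize}
This contradiction proves \eqref{eq:claim}.

\subsection{Change of measure}
Let $P$ and $P'$ be the laws of $(\bX,\bZ)$ and $(\bX,\bZ')$, and let $q'$ be the law of
$\bZ'$. By data processing and \eqref{eq:Wprime}, $D(P'\|P)\le\ell\delta^2/\omega$. Define
\[
\zeta(\mathbf x,\mathbf z)=\log\frac{\Psi(\mathbf z|\mathbf x)}{q'(\mathbf z)} .
\]
By \eqref{eq:claim}, $\E_{P'}\zeta=I(\bX;\bZ')-D(P'\|P)\le\ell(C-3c)$. Moreover,
$\E_Pe^{\zeta^-}\le1+\E_Pe^{-\zeta}\le2$. The Donsker--Varadhan inequality therefore gives
\[
\E_{P'}\zeta^-\le D(P'\|P)+\log2\le\frac{\ell\delta^2}{\omega}+1\le c\ell .
\]
So $\E_{P'}\zeta^+\le\ell(C-2c)$. By Markov's inequality, the event
$\mathcal O=\{\zeta\le\ell(C-c)\}$ satisfies
\[
P'(\mathcal O)\ge1-\frac{C-2c}{C-c}\ge\frac cC .
\]
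Data processing for the indicator of $\mathcal O$ gives
$D(P'\|P)\ge P'(\mathcal O)\log\frac1{P(\mathcal O)}-\log2$. Hence
\[
\log\frac1{P(\mathcal O)}\le\frac Cc\Big(1+\frac{\ell\delta^2}{\omega}\Big)
\le a(1+\ell\delta^2). \eqno\blacksquare
\]

\section{Proof of Theorem \ref{thm:stream}}\label{app:stream}
Write $\kappa=C-R$ and $L=k\log(1/\kappa)+\log(1/\epsilon)$. Throughout, $\kappa$ is below a
threshold that depends only on $W$.

\subsection{Upper bound}
Use the scheme of Section~\ref{sec:ach} with $\rho=\kappa/2$ and
$\ell=\lceil b^2/\rho^2\rceil$. The random codebooks are the shared randomness. Pack
$s=\lfloor\log_2M_0\rfloor$ bits into each symbol of $m$. Then
\[
\ell C\ge s\log2\ge\ell(C-\kappa/2)-2\ge\ell(C-3\kappa/4).
\]
Define $\gamma$ by $1-\gamma=\ell R/(s\log2)$, so that $\kappa/(4C)\le\gamma\le1/2$. The
source appends a symbol in the first block at whose start all its bits are known, and it
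holds otherwise. At most one symbol is completed per block, so for $t\ge1$,
\[
\varphi(S_0(t))=\lfloor(1-\gamma)(t-1)\rfloor\ge(1-\gamma)t-2 .
\]
The lower bound also holds at $t=0$. The derivations of \eqref{eq:path} and \eqref{eq:mgf}
do not depend on the schedule of the source. Hence, for every $T$,
\[
\lambda(\hat S_k(T))\ge(1-\gamma)T-k-2-2\Delta^*,\qquad
\Delta^*:=\max_{0\le t_1\le\dots\le t_k=T}
\Big[\sum_j\Delta_{j,t_j}-\frac\gamma2(T-t_1)\Big].
\]
Summing \eqref{eq:mgf} over the $k-1$ gaps $t_{j+1}-t_j$ gives
\[
\E e^{\Delta^*}\le2^k(1-e^{-\gamma/2})^{-(k-1)}\le(8/\gamma)^k .
\]
So with probability at least $1-\epsilon$, we have
$\Delta^*\le k\log(8/\gamma)+\log(1/\epsilon)\le2L$.

The bits known at time $\tau$ lie in the first $(1-\gamma)\tau/\ell+1$ symbols. With
$T=\lfloor(\tau+d)/\ell\rfloor$, they are therefore decoded correctly with probability at
least $1-\epsilon$, provided that $(1-\gamma)(d/\ell-1)\ge k+3+4L$. This holds for some
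$d=O(\ell L)=O(L/\kappa^2)$.

\subsection{Lower bound}
Let $c_1$ be the constant of Theorem~\ref{thm:conv} for $\epsilon_0=1/2$, and let
$n=\lfloor(c_1/2)^3L/\kappa^3\rfloor$. Both $k/n$ and $\log(1/\epsilon)/n$ are $O(\kappa^3)$.
Hence $k\le n$, $\Lambda\ge L$, and $\Lambda/n$ is small enough for
Theorem~\ref{thm:conv} to apply.

Consider a code with latency $d$. If $d\ge n$, the bound holds. Otherwise, regard the bits
known at time $n-d$ as a message, and fix the best values of the later bits and of the
shared randomness. This gives an $(n,k,M,\epsilon)$-relay code with $\log M\ge(n-d)R-1$. By
Theorem~\ref{thm:conv},
\[
c_1n^{2/3}L^{1/3}\le nC-\log M\le n\kappa+Cd+1 .
\]
The choice of $n$ ensures that $n\kappa\le(c_1/2)n^{2/3}L^{1/3}$. Thus
$Cd+1\ge(c_1/2)n^{2/3}L^{1/3}$, which is at least a constant times $L/\kappa^2$.
\hfill$\blacksquare$

\begin{thebibliography}{99}
\bibitem{CEG} T.~M. Cover and A.~El Gamal, ``Capacity theorems for the relay channel,''
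\emph{IEEE Trans. Inf. Theory}, vol.~25, 1979.
\bibitem{HPS} W.~Huleihel, Y.~Polyanskiy, and O.~Shayevitz, ``Relaying one bit across a
tandem of binary-symmetric channels,'' in \emph{Proc. IEEE ISIT}, 2019.
\bibitem{JL} V.~Jog and P.-L. Loh, ``Teaching and learning in uncertainty,''
\emph{IEEE Trans. Inf. Theory}, vol.~67, 2021.
\bibitem{LS21} Y.~H. Ling and J.~Scarlett, ``Optimal rates of teaching and learning under
uncertainty,'' \emph{IEEE Trans. Inf. Theory}, vol.~67, 2021.
\bibitem{LS23} Y.~H. Ling and J.~Scarlett, ``Multi-bit relaying over a tandem of
channels,'' \emph{IEEE Trans. Inf. Theory}, vol.~69, 2023.
\bibitem{RS} S.~Rajagopalan and L.~J. Schulman, ``A coding theorem for distributed
computation,'' in \emph{Proc. ACM STOC}, 1994.
\bibitem{LS22} Y.~H. Ling and J.~Scarlett, ``Simple coding techniques for many-hop
relaying,'' \emph{IEEE Trans. Inf. Theory}, vol.~68, 2022.
\bibitem{DPK} E.~Domanovitz, T.~Philosof, and A.~Khina, ``The information velocity of
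packet-erasure links,'' in \emph{Proc. IEEE INFOCOM}, 2022.
\bibitem{Strassen} V.~Strassen, ``Asymptotische Absch\"atzungen in Shannons
Informationstheorie,'' in \emph{Trans. Third Prague Conf. Inf. Theory}, 1962.
\bibitem{PPV} Y.~Polyanskiy, H.~V. Poor, and S.~Verd\'u, ``Channel coding rate in the
finite blocklength regime,'' \emph{IEEE Trans. Inf. Theory}, vol.~56, 2010.
\bibitem{Gallager} R.~G. Gallager, \emph{Information Theory and Reliable Communication}.
Wiley, 1968.
\bibitem{AW} Y.~Altu\u{g} and A.~B. Wagner, ``Moderate deviations in channel coding,''
\emph{IEEE Trans. Inf. Theory}, vol.~60, 2014.
\bibitem{BL} G.~J. Bradford and J.~N. Laneman, ``Error exponents for block Markov
superposition encoding with varying decoding latency,'' in \emph{Proc. IEEE ITW}, 2012.
\bibitem{Tan} V.~Y.~F. Tan, ``On the reliability function of the discrete memoryless relay
channel,'' \emph{IEEE Trans. Inf. Theory}, vol.~61, 2015.
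\bibitem{FT} S.~L. Fong and V.~Y.~F. Tan, ``Achievable rates for Gaussian degraded relay
channels with non-vanishing error probabilities,'' \emph{IEEE Trans. Inf. Theory},
vol.~63, 2017.
\bibitem{LTK} S.-H. Lee, V.~Y.~F. Tan, and A.~Khisti, ``Streaming data transmission in the
moderate deviations and central limit regimes,'' arXiv:1512.06298, 2015.
\bibitem{Schulman} L.~J. Schulman, ``Coding for interactive communication,''
\emph{IEEE Trans. Inf. Theory}, vol.~42, 1996.
\bibitem{AKtB} A.~Ashikhmin, G.~Kramer, and S.~ten Brink, ``Extrinsic information transfer
functions: Model and erasure channel properties,'' \emph{IEEE Trans. Inf. Theory},
vol.~50, 2004.
\bibitem{PSS} M.~Peleg, A.~Sanderovich, and S.~Shamai, ``On extrinsic information of good
binary codes operating over Gaussian channels,'' \emph{Eur. Trans. Telecommun.}, vol.~18,
2007.
\bibitem{Zhang} Z.~Zhang, ``Partial converse for a relay channel,''
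\emph{IEEE Trans. Inf. Theory}, vol.~34, 1988.
\bibitem{WOX} X.~Wu, A.~\"Ozg\"ur, and L.-L. Xie, ``Improving on the cut-set bound via
geometric analysis of typical sets,'' \emph{IEEE Trans. Inf. Theory}, vol.~63, 2017.
\bibitem{Pinsker} M.~S. Pinsker, ``Bounds on the probability and of the number of
correctable errors for nonblock codes,'' \emph{Probl. Peredachi Inf.}, vol.~3, 1967.
\bibitem{Sahai} A.~Sahai, ``Why do block length and delay behave differently if feedback is
present?'' \emph{IEEE Trans. Inf. Theory}, vol.~54, 2008.
\bibitem{Hoeffding} W.~Hoeffding, ``Probability inequalities for sums of bounded random
variables,'' \emph{J. Amer. Statist. Assoc.}, vol.~58, 1963.
\bibitem{DO} S.~Dittmer and R.~Ostrovsky, ``Explicit $O(1)$ tree code,'' arXiv:2611.35200,
2026.
\bibitem{Wang} H.~Wang, ``Explicit asymptotically good linear tree codes with efficient
decoding,'' arXiv:2612.00857, 2026.
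\end{thebibliography}
\end{document}
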